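\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\IC{{\mathbb C}}
\def\ID{{\mathbb D}}
\def\IQ{{\mathbb Q}}
\def\IR{{\mathbb R}}
\def\IT{{\mathbb T}}
\def\IZ{{\mathbb Z}}
\def\cS{{\mathcal S}}
\def\eps{\varepsilon}
\def\dbar{\bar d}

\begin{document}

\title{Hyperbolicity and the Bernoulli Property for Strictly Convex Billiards without Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chaos is hard to establish in convex billiards, and the convex tables known to be hyperbolic and ergodic have straight sides or corners. In this paper we construct strictly convex tables with $C^{1,1}$ boundary whose billiard map and billiard flow are Bernoulli. The map has nonzero Lyapunov exponents almost everywhere and satisfies Pesin's entropy formula. This answers, in a strong form, a question of Fan and Hasselblatt. The tables are limits of polygons with rounded corners, and the Bernoulli property passes to the limit by means of a symbolic coding that is stable under the creation of new arcs. Such tables are dense among all convex tables, and they accumulate on the disc in $W^{2,p}$ for every $p<\infty$.
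\end{abstract}

\tableofcontents

\section{Introduction}

Billiards in convex planar tables can be regular or chaotic, and the smoothness of the boundary has much to do with which case occurs. When the boundary is sufficiently smooth and has positive curvature, the caustics of Lazutkin \cite{La73} rule out ergodicity. In the other direction, following Sinai's work on dispersing tables \cite{Si70}, Bunimovich \cite{Bu79} showed that focusing arcs can also produce hyperbolicity, and he proved the Bernoulli property for the stadium and related tables. His defocusing mechanism has since been developed by many authors (cf.~\cite{Wo86, Ma88, Do91, CT98, CM06, DM17}).

The convex tables supplied by this theory contain straight segments, and it took a long time to remove them. Hyperbolicity of certain asymmetric lemon tables, which are bounded by two circular arcs, was proved in \cite{BZZ16, JZ21}. Recently Fan and Hasselblatt \cite{FH26} obtained ergodicity for lemon tables. These tables are strictly convex, but they have corners. Fan and Hasselblatt ask whether there is a strictly convex ergodic billiard with $C^1$ boundary, and they mention the ovals of Benettin and Strelcyn \cite{BS78} as long-standing candidates.

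Ergodicity by itself is a $G_\delta$ property. It can therefore be approached by the category method of \cite{ZK75, KMS86}, which Gruber \cite{Gr90} applied to convex tables. That soft argument gives no hyperbolicity, positive entropy or mixing. The problem we address is whether a table with neither corners nor straight sides can be chaotic in the same sense as the stadium. The obstacle is that defocusing requires every converging wave front to pass through its focus before it is focused again. If a straight side is replaced by a slightly curved one, the focal distances become very long, and the invariant cones are lost.

In this paper we solve the problem with tables whose curvature takes only the values $0$ and $1$. The curved arcs are dense in the boundary, so the table is strictly convex. The flat part is a nowhere dense set of positive length, so the cones survive. Theorem~\ref{main} gives tables of this kind with the following properties.
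\begin{itemize}
\item[(1)] Hyperbolicity: the Lyapunov exponents of the billiard map are nonzero almost everywhere, and the entropy equals the positive exponent.
\item[(2)] The Bernoulli property: it holds for both the map and the flow. In particular both are ergodic and mixing of all orders.
\end{itemize}
To our knowledge, these are the first strictly convex $C^1$ tables for which the billiard has been proved to be mixing.

The curvature of these tables is discontinuous on a set of positive length. Hence the theory of maps with singularities \cite{KS86} and the usual distortion estimates do not apply to them. We use that theory only for approximating tables with finitely many arcs, and we pass to the limit in Ornstein's $\dbar$-metric \cite{Or74}. The idea of deducing $\dbar$-stability of a chaotic system from continuity of entropy is due to Ornstein and Weiss \cite{OW91}; see also \cite{El91} for dispersing billiards. The point that requires work here is that no entropy escapes to small scales when new arcs are created. We prove this by an exact monotonicity formula for pairs of orbits, which yields a finite generator regardless of how short the arcs are. Generators for the stadium were studied earlier by B\"acker and Chernov \cite{BC98}.

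Our tables are not of class $C^2$, the speed of the approximation is not explicit, and we obtain no rate of mixing.

The rest of the paper runs as follows. Section~\ref{sec:results} describes the class of tables and states the theorems. In Section~\ref{sec:exp} we write the derivative of the billiard map in terms of nonnegative matrices, and we show that the Lyapunov exponent is positive and continuous. Section~\ref{sec:coding} contains the symbolic coding of rounded polygons. Theorem~\ref{main} is proved in Section~\ref{sec:proof}, and it is applied to the approximation of arbitrary convex tables in Section~\ref{sec:app}.

\section{Assumptions and Main Results}\label{sec:results}

We identify the plane with $\IC$, denote the closed unit disc by $\ID$, and put $\IT=\IR/\IZ$. A \emph{table} is a compact convex set $Q$ with nonempty interior and $C^1$ boundary, together with a counterclockwise parametrization $\gamma:\IT\to\partial Q$ of constant speed $L$. Thus $L$ is the perimeter, and $\gamma'=Le^{i\psi}$ with $\psi$ continuous and nondecreasing. The table is \emph{strictly convex} if $\partial Q$ contains no segment.

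The collision space is $M=\IT\times(0,\pi)$. A point $x=(s,\alpha)$ stands for the unit vector at $\gamma(s)$ with direction $\theta=\psi(s)+\alpha$. Its ray leaves $Q$ transversally at a single point $\gamma(s_1)$, after a distance $\tau(x)$. The billiard map is $Tx=(s_1,\alpha_1)$, where $\theta=\psi(s_1)-\alpha_1\pmod{2\pi}$. It is a homeomorphism of $M$ and preserves the probability measure
\[
dm=\tfrac12\sin\alpha\,ds\,d\alpha .
\]
The billiard flow $\Phi^t$ preserves the normalized Lebesgue measure $\mu$ on $Q\times S^1$. It is the suspension of $T$ with roof $\tau$, and the mean of the roof is $\bar\tau=\pi\,\mathrm{area}(Q)/L$. These classical facts (cf.~\cite{CM06}) come from the invariant measure on oriented lines and need no further smoothness. Entropy always refers to $m$ or $\mu$.

\subsection{Assumptions}

We work with tables that satisfy two conditions.

\bigskip
\noindent\textbf{(H1) Rolling disc.} $Q=K+\ID$, where $K$ is a compact convex set with nonempty interior.
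\bigskip

Every boundary point then has the form $k+\nu$, where $\nu$ is an outer unit normal of $K$ at $k$, and the disc $k+\ID$ lies in $Q$. For two boundary points we have $(k-k')\cdot(\nu-\nu')\ge0$, so the normal is a $1$-Lipschitz function of the boundary point. Hence $\partial Q$ is of class $C^{1,1}$, and its curvature $\kappa=\psi'/L$ is defined almost everywhere and lies in $[0,1]$.

\bigskip
\noindent\textbf{(H2) Two-valued curvature.} $\kappa\in\{0,1\}$ almost everywhere.
\bigskip

Since $L\int\kappa\,ds=2\pi$ and $L=2\pi+\mathrm{length}(\partial K)$, both values are taken on sets of positive measure. We denote by $\cS$ the class of tables satisfying \textbf{(H1)}--\textbf{(H2)}, with the distance
\[
D(Q,Q')=\|\gamma_Q-\gamma_{Q'}\|_{C^1}+\|\kappa_Q-\kappa_{Q'}\|_{L^1}.
\]
This distance dominates the Hausdorff distance $d_H(Q,Q')=d_H(K,K')$.

We shall see in Lemma~\ref{lem:cocycle} that for $Q\in\cS$ the derivatives $D_xT^n$ exist for almost every $x$, and that there are two Lyapunov exponents $\pm\chi(x)$ with $\chi\ge0$. We put
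\[
\lambda(Q)=\int_M\chi\,dm .
\]

\subsection{Statement of Results}

Our main result is the following.

\begin{theorem}\label{main}
Let $K_*\subset\IC$ be a nonempty compact convex set and let $\delta>0$. There is a table $Q=K+\ID\in\cS$ with $d_H(K,K_*)<\delta$ that has the following properties.
\begin{enumerate}
\item[(1)] \textbf{Geometry:} $Q$ is strictly convex and $\partial Q$ is of class $C^{1,1}$. A dense open subset of $\partial Q$ is a countable union of arcs of unit circles, and the curvature vanishes almost everywhere outside these arcs.
\item[(2)] \textbf{Bernoulli property:} the map $(T,m)$ and the flow $(\Phi^t,\mu)$ are Bernoulli.
\item[(3)] \textbf{Hyperbolicity:} the Lyapunov exponents of $T$ equal $\pm\lambda(Q)$ almost everywhere, and
\[
h(T)=\lambda(Q)>0 .
\]
\end{enumerate}
\end{theorem}

After rescaling, these tables approximate any convex table. This is in contrast with the persistence of caustics under smooth perturbations.

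\begin{theorem}\label{thm:dense}
Let $Q_*$ be a compact convex set with nonempty interior. There is a sequence of strictly convex $C^{1,1}$ tables, each with Bernoulli map, Bernoulli flow and nonzero Lyapunov exponents almost everywhere, that converges to $Q_*$ in the Hausdorff metric. Moreover:
\begin{enumerate}
\item[(1)] if $\partial Q_*$ is of class $C^{1,1}$, the boundaries can be made to converge in $C^{1+\beta}$ for every $\beta<1$;
\item[(2)] if $Q_*$ is a disc, they can be made to converge in $W^{2,p}$ for every $p<\infty$.
\end{enumerate}
\end{theorem}

\section{Nonnegative Matrices and Lyapunov Exponents}\label{sec:exp}

\subsection{Convergence of the Dynamics}

To treat the map and the flow together, we write $(S,\nu)$ for either $(T,m)$ or $(\Phi^1,\mu)$. The ambient space is $M$ in the first case and $\IC\times S^1$ in the second. For a finite Borel partition $\zeta$ of the ambient space, $(S,\zeta)$ denotes the stationary process that records the cells visited by a $\nu$-random orbit.

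\begin{lemma}\label{lem:conv}
Suppose that $Q_k\to Q$ in $\cS$, and let $(S_k,\nu_k)$ and $(S,\nu)$ be the corresponding systems. If $f_k\to f$ in $\nu$-measure, then $f_k\circ S_k^n\to f\circ S^n$ in $\nu$-measure for every $n\ge0$. In particular, for every finite Borel partition $\zeta$, the finite-dimensional distributions of $(S_k,\zeta)$ converge to those of $(S,\zeta)$.
\end{lemma}

\begin{proof}
The measures $\nu_k$ converge to $\nu$ in total variation. By transversality, the point, angle and time of the next collision depend continuously on the ray and on $\gamma\in C^1$. Thus $T_k^nx\to T^nx$ for all $x\in M$.

By recurrence, $\sum_{j\ge0}\tau(T^jx)=\infty$ almost everywhere. So almost every orbit of the flow has finitely many collisions in bounded time, and none at an integer time. It follows that $S_k^nz\to S^nz$ almost everywhere in the case of the flow as well.

Given $\delta>0$, choose a continuous function $g$ with $\nu(f\ne g)<\delta$. Then $g\circ S_k^n\to g\circ S^n$ almost everywhere. By invariance, for every $t>0$,
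\[
\nu_k\big(|f_k-g|\circ S_k^n>t\big)=\nu_k\big(|f_k-g|>t\big)\le\delta+o(1),
\]
while $\nu(f\circ S^n\ne g\circ S^n)<\delta$. Since $\delta$ is arbitrary, the first assertion follows. The second is obtained by applying it to the indicator functions of the cells.
\end{proof}

\subsection{The Derivative of the Billiard Map}

For $Q\in\cS$ and $x\in M$, we write $T^jx=(s_j,\alpha_j)$, $d_j=\sin\alpha_j$ and $\kappa_j=\kappa(s_j)$. The unit disc inscribed at $\gamma(s_0)$ cuts a segment of length $2d_0$ from the outgoing chord. Hence $\tau(x)\ge2d_0$, and in the same way $\tau(x)\ge2d_1$. This gives the defocusing inequality
\begin{equation}\label{defocus}
\tau(x)\ge d_0+d_1 .
\end{equation}
Consequently the functions
\[
u(x)=\tau(x)-d_0-d_1+2(1-\kappa_1)d_1,\qquad v(x)=\frac{2\kappa_1}{d_1}
\]
are nonnegative. We set
\[
A(x)=\begin{pmatrix}1&0\\ v&1\end{pmatrix}\begin{pmatrix}1&u\\0&1\end{pmatrix},
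\qquad A^n(x)=A(T^{n-1}x)\cdots A(x).
\]
Note that
\begin{equation}\label{normA}
1\le\|A^{\pm1}(x)\|\le C/d_1,
\end{equation}
where $C$ depends only on an upper bound for $L$. The next lemma is the familiar cone argument of \cite{Bu79, Wo86}, in a form that needs no continuity of $\kappa$.

\begin{lemma}\label{lem:cocycle}
For almost every $x$, all the derivatives $D_xT^n$ exist. The Lyapunov exponents of $T$ exist almost everywhere and coincide with those of the cocycle $A$.
\end{lemma}

\begin{proof}
For almost every $x$, the function $\psi$ is differentiable at every $s_j$, with $\psi'(s_j)=L\kappa_j$ and $\kappa_j\in\{0,1\}$. Put $r_j=Ls_j$ and $\theta_j=\psi(s_j)+\alpha_j$. By the implicit function theorem applied to
\[
\gamma(s_1)=\gamma(s_0)+\tau e^{i\theta_0},
\]
the parameter $s_1$ is a $C^1$ function of $(s_0,\theta_0)$. Since $\alpha_1=\psi(s_1)-\theta_0\pmod{2\pi}$, the map $T$ is differentiable along the orbit of $x$.

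We differentiate the last display and take the component along $ie^{i\theta_0}$. We also differentiate $\theta_1=2\psi(s_1)-\theta_0$. The result is
\[
d_1\,\delta r_1=-d_0\,\delta r_0+\tau\,\delta\theta_0,\qquad
\delta\theta_1=2\kappa_1\,\delta r_1-\delta\theta_0 .
\]
Introduce the coordinates $\omega_j=\delta\theta_j$ and $y_j=d_j(\delta\theta_j-\delta r_j)$. The first equation becomes $d_1\delta r_1=y_0+(\tau-d_0)\omega_0$. There are two cases.
\begin{itemize}
\item If $\kappa_1=0$, then $y_1=-(y_0+u\omega_0)$ and $\omega_1=-\omega_0$.
\item If $\kappa_1=1$, then $y_1=y_0+u\omega_0$ and $\omega_1=\omega_0+vy_1$.
\end{itemize}
So $D_xT=\pm A(x)$ in these coordinates.

The change of coordinates $(\delta s,\delta\alpha)\mapsto(y,\omega)$ and its inverse have norm at most $C/\sin\alpha$. Since $\log\sin\alpha$ is integrable, this change does not affect the exponents. By \eqref{normA}, the multiplicative ergodic theorem applies to $A$. As $\det A=1$, the two exponents are opposite.
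\end{proof}

\subsection{Positivity and Continuity of the Exponent}

\begin{proposition}\label{prop:exp}
Suppose that $Q\in\cS$ has an ergodic billiard map. Then $\chi=\lambda(Q)>0$ almost everywhere, and the function $\lambda:\cS\to[0,\infty)$ is continuous at $Q$.
\end{proposition}

\begin{proof}
For any table in $\cS$, define
\[
a_n=\int\log\|A^n\|\,dm,\qquad b_n=\int\log (A^n)_{22}\,dm .
\]
The matrices $A^n$ are entrywise at least the identity. Hence $\log(A^n)_{22}$ is nonnegative and superadditive, while $\log\|A^n\|$ is subadditive. Therefore
\begin{equation}\label{sandwich}
\Lambda:=\sup_n\frac{b_n}{n}\ \le\ \lambda=\inf_n\frac{a_n}{n}.
\end{equation}

Each $a_n$ and $b_n$ is a continuous function on $\cS$. Indeed, along a convergent sequence of tables the integrands converge in measure, by Lemma~\ref{lem:conv}. By \eqref{normA} they are bounded by $\sum_{j=1}^n\log(C/d_j)$. Every $d_j$ has the same distribution for all tables, so the integrands are uniformly integrable.

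It follows that $\lambda$ is upper semicontinuous and $\Lambda$ is lower semicontinuous. In view of \eqref{sandwich}, it remains to show that $\Lambda(Q)=\lambda(Q)>0$.

We have $u>0$ when $\kappa_1=0$, and $v>0$ when $\kappa_1=1$. By ergodicity almost every orbit meets both cases. So there are $k\ge1$ and $c>0$ such that
\[
E=\{x:\ \text{all entries of } A^k(x)\text{ are at least } c\}
\]
has positive measure. For almost every $x\in E$ there are infinitely many $n>k$ with $T^nx\in E$. For these $n$,
\[
(A^{n+k}(x))_{22}\ge c^2\,\|A^{n-k}(T^kx)\|
\qquad\text{and}\qquad
(A^{n+k}(x))_{22}\ge1+c^2 .
\]
By Kingman's theorem, the first inequality gives $\Lambda(Q)\ge\lambda(Q)$. The second gives $b_{n+k}>0$ for some $n$, and so $\Lambda(Q)>0$. Finally, $\chi$ is constant almost everywhere by ergodicity.
\end{proof}

\section{Rounded Polygons and Their Symbolic Coding}\label{sec:coding}

\subsection{Rounded Polygons}

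\begin{definition}
A \emph{rounded polygon} is a table $Q=P+\ID$, where $P$ is a convex polygon with nonempty interior whose edge directions lie in $\pi\IQ$.
\end{definition}

The boundary of a rounded polygon consists of one \emph{side} for each edge of $P$ and one \emph{arc} for each vertex. The arc lies on the unit circle centered at the vertex, and its length is the exterior angle there. Thus $Q\in\cS$. We use the following known facts.

\begin{proposition}\label{prop:known}
Let $Q$ be a rounded polygon.
\begin{itemize}
\item[(a)] \textup{(\cite{Bu79}; see also \cite{CH96, CT98, DM17}.)} The billiard map and the billiard flow are Bernoulli.
\item[(b)] \textup{(\cite{KS86}.)} Pesin's formula $h(T)=\lambda(Q)$ holds.
\end{itemize}
\end{proposition}

Part (b) is the entropy formula for planar billiards, applied to a boundary made of finitely many segments and circular arcs.

For part (a), we check that $Q$ is a Bunimovich table. Different arcs lie on different circles. The circle centered at a vertex $c$ is contained in $Q$. It meets $\partial Q$ only along its own arc, because $c+\nu\in\partial Q$ only when $\nu$ is an outer normal of $P$ at $c$. Finally, the lines containing the sides bound a rational polygon $P'\supset Q$, in which almost every trajectory is dense \cite{ZK75}. A trajectory in $Q$ that never reaches an arc is a trajectory in $P'$ that avoids $P'\setminus Q$. Hence such trajectories form a null set.

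\subsection{A Generator for the Map}

Let $Q$ be a rounded polygon, and regard its arcs and sides as half-open intervals. We denote by $\xi$ the finite partition of $M$ that records three data:
\begin{itemize}
\item[(i)] the arc or side that contains $\gamma(s)$;
\item[(ii)] the quadrant $[l\pi/2,(l+1)\pi/2)$, $0\le l\le3$, that contains the outgoing direction $\theta$ modulo $2\pi$;
\item[(iii)] whether $\alpha<\pi/2$ or $\alpha\ge\pi/2$.
\end{itemize}
The data (ii) and (iii) involve no small scale. This is what makes the next statement useful when some arcs are very short.

\begin{proposition}\label{prop:gen}
The partition $\xi$ is a two-sided generator for $(T,m)$.
\end{proposition}

\begin{proof}
By ergodicity, the orbit of almost every $x$ meets both arcs and sides infinitely often, in both directions of time. Let $x$ be such a point, and let $x'$ have the same two-sided $\xi$-name. We show that $x'=x$.

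In this proof, $j\in\IZ$ enumerates the collisions with arcs only. Let $q_j$ be the collision point, $c_j$ the center of the arc, $\alpha_j$ the collision angle and $e_j$ the outgoing velocity. Primes refer to the orbit of $x'$. Put
\[
\Pi_j=\cos\alpha_j-\cos\alpha_j',\qquad e_j'=e^{i\Delta_j}e_j .
\]
By (ii) we can take $|\Delta_j|<\pi/2$. We write $a\wedge b=\mathrm{Im}(\bar ab)$. Since $q_j-c_j$ is the outer unit normal, the outgoing velocity satisfies
\[
(q_j-c_j)\cdot e_j=-\sin\alpha_j,\qquad (q_j-c_j)\wedge e_j=\cos\alpha_j .
\]
For the incoming velocity the two products are $\sin\alpha_j$ and $\cos\alpha_j$.

\medskip
\noindent\emph{Step 1. The flight between two arcs.}
Between the collisions $j$ and $j+1$, both orbits hit the same $k_j\ge0$ sides. We unfold these reflections. The same isometry $G$ straightens both trajectories, and its determinant is $\sigma_j=(-1)^{k_j}$. Put $w=G(c_{j+1})-c_j$. Let $\ell$ be the length of the unprimed trajectory between the two collisions, so that $G(q_{j+1})=q_j+\ell e_j$. Then
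\[
w=(q_j-c_j)+\ell e_j-\big(G(q_{j+1})-G(c_{j+1})\big).
\]
Taking the two products with $e_j$ gives
\begin{equation}\label{flight}
w\cdot e_j=\ell-\sin\alpha_j-\sin\alpha_{j+1},\qquad
w\wedge e_j=\cos\alpha_j-\sigma_j\cos\alpha_{j+1}.
\end{equation}
Summing \eqref{defocus} over the $k_j+1$ chords shows that $w\cdot e_j\ge0$, with strict inequality if $k_j\ge1$. The same statements hold for the primed orbit, with the same vector $w$.

Put $B_j=w\cdot(e_j+e_j')\ge0$. Since $e_j'-e_j=i\tan(\Delta_j/2)\,(e_j+e_j')$, we have
\[
w\wedge(e_j'-e_j)=B_j\tan(\Delta_j/2).
\]
The second identity in \eqref{flight}, for the two orbits, now yields
\begin{equation}\label{kick}
\sigma_j\Pi_{j+1}=\Pi_j+B_j\tan(\Delta_j/2).
\end{equation}

\medskip
\noindent\emph{Step 2. The reflection at an arc.}
The angle between the two incoming velocities at collision $j+1$ is $\sigma_j\Delta_j$. A reflection with collision angle $\alpha$ rotates the velocity by $2\alpha$. Hence
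\[
\Delta_{j+1}\equiv\sigma_j\Delta_j+2(\alpha_{j+1}'-\alpha_{j+1})\pmod{2\pi}.
\]
By (ii) and (iii), the left side has modulus less than $\pi/2$ and the right side has modulus less than $3\pi/2$. So the congruence is an equality. The cosine is decreasing and $1$-Lipschitz on $(0,\pi)$, and therefore
\begin{equation}\label{twist}
\Delta_{j+1}=\sigma_j\Delta_j+C_{j+1}\Pi_{j+1}\qquad\text{for some } C_{j+1}\ge2 .
\end{equation}

\medskip
\noindent\emph{Step 3. Monotonicity.}
Choose signs $\varsigma_j=\pm1$ with $\varsigma_{j+1}=\sigma_j\varsigma_j$, and put $X_j=\varsigma_j\Pi_j$ and $Y_j=\varsigma_j\Delta_j$. Equations \eqref{kick} and \eqref{twist} become
\begin{equation}\label{recursion}
X_{j+1}=X_j+B_j\tan(Y_j/2),\qquad Y_{j+1}=Y_j+C_{j+1}X_{j+1},
\end{equation}
where $B_j\ge0$, $C_j\ge2$ and $|Y_j|<\pi/2$ for all $j\in\IZ$.

Suppose that $X_j\ne0$ for some $j$. Changing all signs if necessary, we may assume $X_j>0$.
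\begin{itemize}
\item If $Y_j\ge0$, induction gives $X_n\ge X_j$ and $Y_{n+1}\ge Y_n+2X_j$ for all $n\ge j$.
\item If $Y_j<0$, backward induction gives $X_n\ge X_j$ and $Y_{n-1}\le Y_n-2X_j$ for all $n\le j$.
\end{itemize}
Both conclusions contradict the boundedness of $Y_n$. Hence $X_j=0$ for all $j$.

By \eqref{recursion}, the sequence $Y_j$ is then constant and $B_j\tan(Y_j/2)=0$. The orbit meets a side, so some $B_j$ is positive, and thus $Y_j=0$ for all $j$. The two orbits therefore have the same angle and the same outgoing direction at a collision with the same arc. These data determine the normal, and hence the point of the arc. So $x=x'$.
\end{proof}

\subsection{A Generator for the Flow}

For $z\in Q\times S^1$, let $W(z)$ be the word formed by the $\xi$-labels of the collisions of $z$ during the time interval $(0,1]$. The word may be empty. We regard $W$ as a countable partition. Its length $|W|$ satisfies
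\begin{equation}\label{meanlength}
\int|W|\,d\mu=1/\bar\tau .
\end{equation}
For $R\ge1$, let $W^R$ be the finite partition obtained by merging all words longer than $R$ into one cell.

\begin{lemma}\label{lem:flowgen}
If $\xi$ has at most $a$ labels, then
\[
h(\Phi^1)\le h(\Phi^1,W^R)+\log(2a)\int_{\{|W|>R\}}|W|\,d\mu+2^{-R}.
\]
\end{lemma}

\begin{proof}
Let $p(w)$ be the measure of the cell of a word $w$, and put $q(w)=(2a)^{-|w|}$. Using $p\log(1/p)\le p\log(1/q)+q$, we get
\[
H(W\,|\,W^R)\le\sum_{|w|>R}p(w)\log\frac1{p(w)}
\le\log(2a)\int_{\{|W|>R\}}|W|\,d\mu+2^{-R}.
\]
In particular $H(W)<\infty$. It suffices now to show that $W$ is a generator for $\Phi^1$.

The $W$-name of $z$ determines the two-sided $\xi$-name of the last collision before time $0$. By Proposition~\ref{prop:gen}, two typical points with the same $W$-name lie on the same chord. If they are distinct, we can write them as $z$ and $z'=\Phi^tz$, where $t>0$ and $z$ has no collision in $(0,t]$.

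The map $\Phi^1$ is ergodic. So for almost every $z$ and every $t>0$, there is an integer $n\ge1$ such that $z$ has a collision in $(n,n+t]$. Then $z'$ has more collisions in $(0,n]$ than $z$ has. This contradicts the equality of their names.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

The proof has four steps.
\begin{itemize}
\item[(i)] We bend every side of a rounded polygon through a small angle, which creates a new short arc in its middle.
\item[(ii)] We use the generators of Section~\ref{sec:coding} to show that this changes every finite-valued process only slightly in the $\dbar$-metric.
\item[(iii)] We repeat the operation with rapidly decreasing angles.
\item[(iv)] We verify the assertions of the theorem for the limit table.
\end{itemize}

\subsection{Preliminaries on Finitely Determined Processes}

For stationary processes $X$ and $Y$ on the same finite alphabet, $\dbar(X,Y)$ is the infimum of $\mathbb P(X_0\ne Y_0)$ over all stationary couplings. This metric is complete. Convergence in $\dbar$ implies convergence of the finite-dimensional distributions and of the entropy.

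A process $X$ is \emph{finitely determined} if every sequence of ergodic processes that converges to $X$ in finite-dimensional distributions and in entropy also converges to $X$ in $\dbar$. We need the following results of Ornstein.

\begin{proposition}[\cite{Or74}; see also \cite{Sh96}]\label{prop:ornstein}\
\begin{itemize}
\item[(a)] If $S$ is Bernoulli, then $(S,\zeta)$ is finitely determined for every finite partition $\zeta$.
\item[(b)] A $\dbar$-limit of finitely determined processes is finitely determined.
\item[(c)] Let $\zeta_1\le\zeta_2\le\cdots$ be finite partitions that together generate the $\sigma$-algebra. If every $(S,\zeta_j)$ is finitely determined, then $S$ is Bernoulli.
\item[(d)] A flow is Bernoulli if its time-one map is Bernoulli.
\end{itemize}
\end{proposition}

\subsection{Bending the Sides}

Let $Q_0=P_0+\ID$ be a rounded polygon. Suppose that $P_0$ has $N$ edges and that its smallest exterior angle is $\beta$. For $\eps\in\pi\IQ$ with $0<2\eps<\beta$, we attach to the outside of each edge an isosceles triangle with base angles $\eps$. Call the resulting polygon $P_\eps$. It has the following properties.
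\begin{itemize}
\item An edge of length $l$ is replaced by two edges of length $l/(2\cos\eps)$, whose directions differ from the old one by $\pm\eps$.
\item The exterior angle at each of the $N$ new vertices is $2\eps$.
\item The normal cone at each old vertex shrinks by $\eps$ on each side.
\end{itemize}
Thus $P_\eps\supset P_0$ is convex, and $Q_\eps=P_\eps+\ID$ is a rounded polygon. Below, $\eps$ tends to $0$ through the admissible values.

We start all parametrizations at the midpoint of the arc of one fixed old vertex. This point and its tangent do not depend on $\eps$. The lengths of all arcs and sides converge as $\eps\to0$, the new arcs shrinking to the midpoints of the sides of $Q_0$. Hence
\begin{equation}\label{bendconv}
D(Q_\eps,Q_0)\to0 .
\end{equation}

Let $\xi_\eps$ be the generator of Proposition~\ref{prop:gen} for $Q_\eps$. Its $a=32N$ labels do not depend on $\eps$. Let $\xi_0$ be the generator for $Q_0$, refined by cutting each side at its midpoint. We give it the same labels, the cells that correspond to the new arcs being empty. Then the labels assigned by $\xi_\eps$ and $\xi_0$ agree outside a set whose measure tends to zero.

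\subsection{Stability in the $\dbar$-Metric}

As before, $S_\eps$ denotes either the map $T_\eps$ or the time-one map $\Phi^1_\eps$ of the table $Q_\eps$. We write $H_\eps$ for the entropy of partitions with respect to the corresponding measure.

\begin{lemma}\label{lem:noloss}
For every $\delta>0$ there is a finite Borel partition $\eta$, independent of $\eps$, such that
\[
\liminf_{\eps\to0}h(S_\eps,\eta)\ge h(S_0)-\delta .
\]
\end{lemma}

\begin{proof}
By \eqref{bendconv} and Propositions~\ref{prop:exp} and \ref{prop:known},
\[
h(T_\eps)=\lambda(Q_\eps)\longrightarrow\lambda(Q_0)=h(T_0)<\infty .
\]
Abramov's formula $h(\Phi_\eps^1)=h(T_\eps)/\bar\tau_\eps$ gives the same convergence for the flows. We shall use the inequality $h(S,\eta')\le h(S,\eta)+H(\eta'|\eta)$. The last term tends to zero when $\eta'$ and $\eta$ have a fixed finite set of labels and agree outside a set whose measure tends to zero.

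For the map we take $\eta=\xi_0$. By Proposition~\ref{prop:gen},
\[
h(T_\eps)=h(T_\eps,\xi_\eps)\le h(T_\eps,\xi_0)+o(1),
\]
which proves the lemma in this case.

For the flow, let $W_\eps$ be the word defined by $Q_\eps$ and $\xi_\eps$, for $\eps\ge0$. We extend it by the empty word outside $Q_\eps\times S^1$. For $\mu_0$-almost every $z$, the collisions in $Q_0$ during $[0,1]$ are finite in number, avoid the times $0$ and $1$, and avoid the boundaries of the cells of $\xi_0$. For such $z$ we have $W_\eps(z)=W_0(z)$ when $\eps$ is small. Together with \eqref{meanlength}, this gives for each fixed $R$
\[
\int_{\{|W_\eps|>R\}}|W_\eps|\,d\mu_\eps
=\frac1{\bar\tau_\eps}-\int_{\{|W_\eps|\le R\}}|W_\eps|\,d\mu_\eps
\longrightarrow\int_{\{|W_0|>R\}}|W_0|\,d\mu_0 .
\]
Choose $R$ so that
\[
\log(2a)\int_{\{|W_0|>R\}}|W_0|\,d\mu_0+2^{-R}<\delta,
\]
and take $\eta=W_0^R$. By Lemma~\ref{lem:flowgen},
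\[
h(\Phi^1_\eps)\le h(\Phi^1_\eps,W_\eps^R)+\delta+o(1)\le h(\Phi^1_\eps,\eta)+\delta+o(1). \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:stable}
For every finite Borel partition $\zeta$, as $\eps\to0$,
\[
h(S_\eps,\zeta)\to h(S_0,\zeta)\qquad\text{and}\qquad
\dbar\big((S_\eps,\zeta),(S_0,\zeta)\big)\to0 .
\]
\end{proposition}

\begin{proof}
Write $\zeta^n_\eps=\bigvee_{j=0}^{n-1}S_\eps^{-j}\zeta$, and similarly for other partitions. By Lemma~\ref{lem:conv}, $H_\eps(\zeta_\eps^n)\to H_0(\zeta_0^n)$ for each $n$. Since $h(S_\eps,\zeta)\le H_\eps(\zeta_\eps^n)/n$, we obtain
\[
\limsup_{\eps\to0} h(S_\eps,\zeta)\le h(S_0,\zeta).
\]

For the opposite bound, fix $\delta>0$ and take $\eta$ from Lemma~\ref{lem:noloss}. For every $n$,
\[
h(S_\eps,\eta)\le h(S_\eps,\zeta)+\frac1nH_\eps(\eta_\eps^n\,|\,\zeta_\eps^n).
\]
We first let $\eps\to0$, applying Lemma~\ref{lem:conv} to $\eta\vee\zeta$, and then let $n\to\infty$. This gives
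\begin{align*}
h(S_0)-\delta
&\le\liminf_{\eps\to0}h(S_\eps,\zeta)+h(S_0,\eta\vee\zeta)-h(S_0,\zeta)\\
&\le\liminf_{\eps\to0}h(S_\eps,\zeta)+h(S_0)-h(S_0,\zeta).
\end{align*}
Since $h(S_0)$ is finite and $\delta$ is arbitrary, the entropies converge.

The finite-dimensional distributions converge by Lemma~\ref{lem:conv}. All the systems are Bernoulli by Proposition~\ref{prop:known}. So Proposition~\ref{prop:ornstein}(a) gives convergence in $\dbar$.
\end{proof}

\subsection{Construction of the Table}

On each of the two ambient spaces, we fix an increasing sequence of finite Borel partitions that together generate the Borel $\sigma$-algebra. We denote both sequences by $\zeta_1\le\zeta_2\le\cdots$.

Choose a convex polygon $P^{(1)}$ with nonempty interior, with edge directions in $\pi\IQ$, and with $d_H(P^{(1)},K_*)<\delta/2$. Put $\delta_0=\delta/2$ and $j_0=0$.

Suppose that $Q^{(n)}=P^{(n)}+\ID$ has been defined. Let $T^{(n)}$ be its billiard map, and let $S^{(n)}$ stand for either of its two systems. Let $N_n$ be the number of edges of $P^{(n)}$ and $\beta_n$ its smallest exterior angle. We choose $\delta_n>0$ and an integer $j_n>j_{n-1}$ such that
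\begin{equation}\label{choice1}
\delta_n\le\delta_{n-1}/2,\qquad 4\delta_n<\beta_n,\qquad N_n\delta_n\le2^{-n},
\end{equation}
and
\begin{equation}\label{choice2}
h(T^{(n)},\zeta_{j_n})\ge h(T^{(n)})-\delta_n .
\end{equation}
We then obtain $P^{(n+1)}$ by bending $P^{(n)}$ through an admissible angle $\eps_n\le\delta_n$. By \eqref{bendconv} and Proposition~\ref{prop:stable}, we can take $\eps_n$ so small that
\begin{equation}\label{choice3}
D(Q^{(n+1)},Q^{(n)})<\delta_n
\end{equation}
and, for both systems and all $j\le j_n$,
\begin{equation}\label{choice4}
\dbar\big((S^{(n+1)},\zeta_j),(S^{(n)},\zeta_j)\big)<\delta_n,\qquad
\big|h(S^{(n+1)},\zeta_j)-h(S^{(n)},\zeta_j)\big|<\delta_n .
\end{equation}
Note that $\sum_{k\ge n}\delta_k\le2\delta_n$.

Let $K$ be the closure of the increasing union of the polygons $P^{(n)}$, and put $Q=K+\ID$. By \eqref{choice3}, $K$ is compact and $d_H(K,K_*)<\delta$. The parametrizations converge in $C^1$ to a constant speed parametrization of $\partial Q$. The curvatures converge in $L^1$, and their limit is the curvature of $\partial Q$. It takes only the values $0$ and $1$. Hence $Q\in\cS$, and $Q^{(n)}\to Q$ in $\cS$.

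\subsection{Properties of the Limit Table}

We now prove the three assertions of Theorem~\ref{main}.

\medskip
\noindent\textbf{Geometry.}
Let $c$ be a vertex of $P^{(n)}$. In all later steps together, its normal cone loses an angle of at most $2\sum_{k\ge n}\eps_k\le4\delta_n<\beta_n$. A vector that is an outer normal at $c$ for all later polygons is an outer normal of $K$ at $c$. Thus $c$ is a corner of $K$.

Each step multiplies the edge lengths by $1/(2\cos\eps_n)\le2/3$. So these corners are dense in $\partial K$. A corner cannot lie in the relative interior of a boundary segment, and hence $\partial K$ contains no segment. Each face of $Q$ is a translate of a face of $K$, so $Q$ is strictly convex. Its boundary is $C^{1,1}$ by \textbf{(H1)}.

Each of these corners gives an open arc of a unit circle in $\partial Q$. The arcs coming from the vertices of $P^{(n)}$ have total length at least $2\pi-4N_n\delta_n$, which tends to $2\pi$ by \eqref{choice1}. The total curvature of $\partial Q$ is $2\pi$, so $\kappa=0$ almost everywhere outside the arcs. By strict convexity, every open interval of $\partial Q$ carries positive total curvature, and therefore meets an arc. This proves (1).

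\medskip
\noindent\textbf{The Bernoulli property.}
Fix $j$, and let $S$ be either $T$ or $\Phi^1$ for the table $Q$. By \eqref{choice4}, the processes $(S^{(n)},\zeta_j)$ form a Cauchy sequence in $\dbar$. By Lemma~\ref{lem:conv}, their limit is $(S,\zeta_j)$.

Each of them is finitely determined, by Propositions~\ref{prop:known}(a) and \ref{prop:ornstein}(a). Hence so is $(S,\zeta_j)$, by Proposition~\ref{prop:ornstein}(b). Parts (c) and (d) of that proposition show that $T$ and $\Phi^t$ are Bernoulli. This proves (2).

\medskip
\noindent\textbf{Hyperbolicity and entropy.}
Since $T$ is ergodic, Proposition~\ref{prop:exp} applies to $Q$. The exponents are therefore $\pm\lambda(Q)\ne0$ almost everywhere, and
\[
h(T^{(n)})=\lambda(Q^{(n)})\longrightarrow\lambda(Q).
\]
By $\dbar$-convergence, for every $j$ we have
\[
h(T,\zeta_j)=\lim_{n\to\infty}h(T^{(n)},\zeta_j)\le\lambda(Q).
\]
Thus $h(T)\le\lambda(Q)$. On the other hand, \eqref{choice2} and \eqref{choice4} give
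\[
h(T)\ge h(T,\zeta_{j_n})\ge h(T^{(n)},\zeta_{j_n})-2\delta_n\ge h(T^{(n)})-3\delta_n .
\]
Letting $n\to\infty$, we get $h(T)\ge\lambda(Q)$. This proves (3) and completes the proof of Theorem~\ref{main}. \qed

\section{Applications to the Approximation of Convex Tables}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Strict convexity, the Bernoulli property and hyperbolicity are preserved by homotheties. For $\rho>0$, apply Theorem~\ref{main} with $K_*=\rho^{-1}Q_*$ and $\delta=1$. The table $\rho Q$ lies within Hausdorff distance $2\rho$ of $Q_*$. Letting $\rho\to0$ gives the first assertion.

Suppose next that $\partial Q_*$ is of class $C^{1,1}$. After rescaling, we may assume that its curvature is at most $1$. Let $g$ be the support function of $Q_*$. The measure $g''+g$ is the image of arclength under the Gauss map, so it dominates Lebesgue measure on the circle. Hence $g-1$ is the support function of a compact convex set $K_*$, and $Q_*=K_*+\ID$. (This is Blaschke's rolling theorem.)

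Apply Theorem~\ref{main} to $K_*$ with $\delta\to0$. We obtain tables $Q_k=K_k+\ID$ that converge to $Q_*$. Let $\gamma_*$ parametrize $\partial Q_*$ with constant speed, and choose the starting points so that $\gamma_k(0)\to\gamma_*(0)$. The second derivatives
\[
\gamma_k''=iL_k^2\kappa_ke^{i\psi_k}
\]
are uniformly bounded. So the sequence $\gamma_k$ is relatively compact in $C^{1+\beta}$ for every $\beta<1$, and its only possible limit is $\gamma_*$. This proves (1).

If $Q_*=\ID$, then $K_*$ is a point. The part of $\partial Q_k$ on which $\kappa_k=0$ has length $L_k-2\pi$, which tends to zero. Thus $\kappa_k\to1$ in measure, and $\gamma_k''\to\gamma_*''$ in $L^p$ for every $p<\infty$. This proves (2).
\end{proof}

\end{document}
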